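# Pirogov–Sinai theory for long-range interactions at the optimal decay rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the low-temperature phase diagram, and all periodic Gibbs measures, of lattice spin systems with long-range interactions and no symmetry. For ferromagnetic couplings of order $|x-y|^{-\alpha}$ we cover every $\alpha>d$ when $d\ge2$, and $1<\alpha\le2$ when $d=1$. For small perturbations of arbitrary sign we cover every $\alpha>d+1$. All three ranges are optimal. The previous general theory required $d\ge 2$ and $\alpha>3d+1$.

## 1. Introduction

Pirogov–Sinai theory describes the coexistence of phases that are not related by a symmetry. For finite-range interactions in $d\ge2$ it is due to Pirogov and Sinai [PS]. Zahradník [Z] proved that it gives all translation-invariant Gibbs measures.

**Previous results.** For interactions decaying like $|x-y|^{-\alpha}$, the best general theory I know of is Park's [P], from 1988. It treats weak two-body perturbations of short-range models and needs $\alpha>3d+1$; see [ABFW, §7] and [ABMRW, §1].

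Slower decay has been reached when a symmetry relates the phases:

- For $d\ge2$, there are contour proofs for $\alpha>d+1$ [GGR] and for $\alpha>d$ [ABEH, ABFW, EWZZ], and a cluster expansion for the Ising model [ABMRW]. Spin-flip symmetric perturbations are treated in [U].
- For $d=1$ and $1<\alpha\le2$, see [D, FS, CFMP, BC].

First-order transitions are also known in particular long-range models, through reflection positivity [FILS, BCC] and for certain one-dimensional gases [J].

Affonso, Bissacot, Faria and Welsch [ABFW, §7] pose the problem of extending Park's theory to ferromagnetic interactions with any $\alpha>d$. Cassandro, Ferrari, Merola and Presutti [CFMP] propose extending Pirogov–Sinai theory to one-dimensional long-range systems.

**What is new.** Theorem 1 constructs the pure phases, shows that they generate all periodic Gibbs measures, and proves the Gibbs phase rule with $C^1$ coexistence manifolds. It assumes neither symmetry nor a decay rate, only summability and a Peierls condition. Corollary 2 settles both problems above. Corollary 3 replaces $3d+1$ by the optimal $d+1$ for perturbations of arbitrary sign, including many-body ones. We do not address analyticity or non-periodic states.

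**Method.** The starting point is the idea used by Jorritsma, Komjáthy and Mitsche [JKM, §3] for long-range percolation. They split a delocalized cluster into blocks, count each block by Peierls' argument, and count the placements of the blocks through a spanning tree of long edges. We apply this to the contours of a spin configuration, joined by an independent auxiliary percolation.

The count in [JKM] needs $\alpha>d+1$. We remove this restriction by always attaching the next block along the *first* available edge, so that the possible placements form disjoint events. Counting by means of a random procedure also underlies [HST] and the work cited there.

We use no cluster expansion. In its place is an entropy argument that combines Matheron's dead leaves model with Shearer's inequality. Convergence within a phase is proved by cluster swapping, as in [S].

## 2. Setting and results

Let $S$ be a finite set with $|S|\ge2$. Let $Q\subseteq S$ be a set of $r\ge1$ spin values, the ground states. Write $|v|$ for the sup norm on $\mathbb Z^d$, and call $y,z$ *neighbours* if $|y-z|=1$.

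A *link* is a finite set $X\subset\mathbb Z^d$ with $|X|\ge2$. Links of size two are *pairs* and are denoted by $E$. A configuration *cuts* a link if it is not constant on it. For finite $V$ and $q\in Q$, let $\Omega_V^q$ be the set of configurations equal to $q$ off $V$, and put $\Omega^q=\bigcup_V\Omega^q_V$.

All interactions are translation invariant and absolutely summable. The Hamiltonian is
$$H(\sigma)=\sum_X\Phi_X(\sigma)-\sum_xh(\sigma_x),\qquad h\in\mathbb H:=\Big\{h\in\mathbb R^Q:\sum_q h(q)=0\Big\},$$
with $h=0$ on $S\setminus Q$. We call $\Phi$ *normalized* if $\Phi_X(\sigma)=0$ whenever $X$ is a link not cut by $\sigma$, or $X=\{x\}$ with $\sigma_x\in Q$.

Every interaction can be put in this form without changing its Gibbs measures. Subtract $|X|^{-1}\sum_{x\in X}\Phi_X(\sigma_x,\dots,\sigma_x)$ from each link term and add it to the one-body part. Then subtract a constant and split off $h$. This operation is linear and at most doubles the norm of each link term.

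A *$K$-weight* is a translation-invariant family $J_X\ge0$, indexed by links, such that:

- **(W1)** $\sum_{E\ni0}J_E\le K$.
- **(W2)** $\sum_{X\supsetneq E}J_X\le J_E$ for every pair $E$.
- **(W3)** $J_{\{y,z\}}\ge1$ for neighbours $y,z$. If $d=1$, then $J_{\{y,z\}}\ge|y-z|^{-2}$ for all $y\ne z$.

Fix $a>0$ and put
$$j_X=e^{-a(|X|-2)}J_X,\qquad \|\eta\|=\#\{y:\eta_y\notin Q\}+\sum_{E\text{ cut by }\eta}J_E .$$
For $\rho>0$, let $\mathcal C(J,a,\rho)$ be the set of normalized $\Phi$ such that $\|\Phi_X\|_\infty\le j_X$ for every link and
$$\sum_X\Phi_X(\eta)\ge\rho\|\eta\|\qquad\text{for all }q\in Q,\ \eta\in\Omega^q. \tag{P}$$

Let $\mu_V^q$ be the Gibbs measure in $V$ with boundary condition $q$ at inverse temperature $\beta$. Put $\Lambda_n=\{-n,\dots,n\}^d$.

**Theorem 1.** There are constants $\beta_0$ and $C$, depending only on $d,|S|,K,a,\rho$, with the following property. Let $J$ be a $K$-weight and $\beta\ge\beta_0$. To each $\Phi\in\mathcal C(J,a,\rho)$ and $h\in\mathbb H$ corresponds a nonempty set $\mathrm{St}(\Phi,h)\subseteq Q$ such that:

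1. For $q\in\mathrm{St}(\Phi,h)$, the limit $\mu^q=\lim_n\mu^q_{\Lambda_n}$ exists and is an extremal, translation-invariant Gibbs measure. Moreover,
$$\mu^q(\sigma_0\ne q)\le e^{-\beta\rho/8}\qquad\text{and}\qquad h(q)\ge\max h-Ce^{-\beta\rho/8}.$$
2. Every periodic Gibbs measure is a convex combination of these $\mu^q$.
3. For each $\Phi$ there is a bi-Lipschitz bijection $\Theta:\mathbb H\to\mathbb H$ such that $\mathrm{St}(\Phi,h)$ is the set of maximizers of $q\mapsto\Theta(h)(q)$. In particular, all $r$ phases coexist at exactly one $h$.
4. Let $t\mapsto\Phi^t\in\mathcal C(J,a,\rho)$ be affine on an open convex subset of $\mathbb R^m$, where $m\ge0$. For $\emptyset\ne R\subseteq Q$, the set $\{(t,h):\mathrm{St}(\Phi^t,h)=R\}$ is a $C^1$ submanifold of codimension $|R|-1$.

**Corollary 2 (ferromagnetic interactions).** Let $Q=S$, and let $\Phi$ be a pair interaction satisfying
$$c\,\kappa(y-z)\mathbf 1_{\sigma_y\ne\sigma_z}\le\Phi_{\{y,z\}}(\sigma)\le\kappa(y-z)\mathbf 1_{\sigma_y\ne\sigma_z},$$
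where $c>0$ and $\kappa\ge0$ is even and summable. If $d\ge2$, assume $\kappa>0$ on the coordinate unit vectors. If $d=1$, assume $\inf_{v\ne0}v^2\kappa(v)>0$. Then Theorem 1 applies.

For example, the Blume–Capel model with couplings $|y-z|^{-\alpha}(\sigma_y-\sigma_z)^2$ and spins in $\{-1,0,1\}$ has exactly one triple point at each sufficiently low temperature. This holds for $\alpha>d\ge2$, and for $d=1$ with $1<\alpha\le2$.

**Corollary 3 (arbitrary signs).** Let $d\ge2$. Let $H^0$ have finite range and satisfy the classical Peierls condition: for some $\rho_0>0$, all $q\in Q$ and all $\eta\in\Omega^q$,
$$H^0(\eta)-H^0(q)\ge\rho_0\,\#\{y:\eta_y\notin Q\text{ or }\eta_y\ne\eta_z\text{ for a neighbour }z\}.$$
For every $a_0>0$ there is $\varepsilon_0>0$ such that Theorem 1 applies, after normalization, to every perturbation of $H^0$ by an interaction $\Psi$ with
$$\sum_{X\ni0}e^{a_0|X|}(1+\operatorname{diam}X)\|\Psi_X\|_\infty\le\varepsilon_0 .$$
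The threshold $\beta_0$ does not depend on $\Psi$.

Finitely many periodic ground states reduce to constant ones by the usual passage to block spins.

**Optimality.** For $\alpha\le d$ the interaction is not summable. For $d=1$ and $\alpha>2$ there is no phase transition [Ru].

For $d<\alpha\le d+1$, adding $\varepsilon|y-z|^{-\alpha}\sigma_y\sigma_z$ to the nearest-neighbour Ising ferromagnet, with any $\varepsilon>0$, destroys the spontaneous magnetization at every temperature [BCK]. Parts 1–3 of Theorem 1 and spin-flip symmetry would give magnetized states at $h=0$. So Corollary 3 cannot extend to these exponents.

## 3. Counting delocalized contours

This section does not involve $\Phi$. Give $S$ any abelian group structure.

**Lemma 4.** There is a countable set of *contours*. Each contour $\gamma$ has a size $|\gamma|\ge1$, a finite hull $\bar\gamma\subset\mathbb Z^d$, and a function $u_\gamma:\mathbb Z^d\to S$ vanishing off $\bar\gamma$. Each $\sigma\in\Omega^q$ has a finite set $\Gamma(\sigma)$ of contours, and the following hold.

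- **(C1)** $\sigma=q+\sum_{\gamma\in\Gamma(\sigma)}u_\gamma$.
- **(C2)** Let $\Gamma\subseteq\Gamma(\sigma)$ and $\eta=q+\sum_{\gamma\in\Gamma}u_\gamma$. Then $\sum_{\gamma\in\Gamma}|\gamma|\le4\|\eta\|$, and $\eta_z-\eta_y\in\{0,\sigma_z-\sigma_y\}$ for neighbours $y,z$.
- **(C3)** For some $\zeta=\zeta(d,|S|,a)\in(0,1)$ and all $y$, we have $\sum_{\gamma:\,y\in\bar\gamma}\zeta^{|\gamma|}\le a$.

*Proof for $d\ge2$.* Work in the neighbour graph. Consider the endpoints of the neighbour pairs cut by $\sigma$. A contour of $\sigma$ is a connected component $\gamma$ of this set, together with $\sigma|_\gamma$. Its size is its number of sites. Its hull is the complement of the unbounded component of $\mathbb Z^d\setminus\gamma$.

Give the step $y\to z$ the increment $(\sigma_z-\sigma_y)\mathbf 1_{y,z\in\gamma}$. A triangle on which $\sigma$ is not constant lies in a single contour, so the increments sum to zero around every triangle. Triangles generate all cycles: diagonal steps reduce to coordinate steps, and a unit square is two triangles. Hence the increments are the gradient of a function $u_\gamma$, which we choose to vanish off $\bar\gamma$.

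Comparing gradients gives (C1) and the second part of (C2). Every site of every $\gamma\in\Gamma$ lies in a neighbour pair cut by $\eta$, so $\sum_\Gamma|\gamma|\le2\|\eta\|$.

If $|\gamma|=n$ and $y\in\bar\gamma$, then $\gamma$ contains $y+(i,0,\dots,0)$ for some $0\le i<n$. So there are at most $n(9^d|S|)^n$ such contours, which gives (C3).

*Proof for $d=1$.* The construction is related to the triangles of [CFMP]. Put the charge $\sigma_{y+1}-\sigma_y$ at $y+\frac12$ whenever it is nonzero. The charges sum to zero.

While charges remain, take the two closest ones, choosing the leftmost pair in case of a tie. Move the left charge $c$ onto the right one and add them. Delete the result if it is zero. If $I$ is the interval of $\ell$ sites between the two charges, this move subtracts $c\mathbf 1_I$ from the configuration. In other words, it repaints $I$ with the spin on its left.

The mergers form ordered binary trees, each ending in a deletion. A contour is one such tree, with its positions and charges. Summing over its moves, set
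$$u_\gamma=\sum c\mathbf 1_I,\qquad\bar\gamma=\bigcup I,\qquad|\gamma|=\sum(1+\log\ell).$$
The gradient of $u_\gamma$ consists of the initial charges of $\gamma$. This gives (C1) and the second part of (C2).

Let $G(\eta)=\sum_{y<z}(z-y)^{-2}\mathbf 1_{\eta_y\ne\eta_z}$, so that $G(\eta)\le\|\eta\|$. Starting from $\eta$, perform the moves of $\Gamma$ in their original order. At each move, the charges present are among those present in the full process. So the $\ell$ sites on each side of $I$ carry a constant spin, different from the spin on $I$.

Repainting $I$ therefore has the following effect on $G$:

- Pairs between $I$ and the $\ell$ sites on its left decrease it by at least $\sum_{k\le\ell}k\cdot k^{-2}\ge\log\ell$.
- Pairs between $I$ and the $\ell$ sites on its right do not increase it.
- All other pairs increase it by at most $2\ell\sum_{k>\ell}k^{-2}\le2$.

Thus $\sum(\log\ell-2)\le G(\eta)$. The number of moves is at most the number of charges of $\eta$, which is at most $G(\eta)$. Hence $\sum_\Gamma|\gamma|\le4G(\eta)$.

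Up to translation, a contour with $n$ moves is determined by its tree, its moved charges and its lengths $\ell_1,\dots,\ell_n$. There are at most $4^n$ trees, and $|\bar\gamma|\le\prod_i2\ell_i$. So the sum in (C3) is at most
$$\sum_{n\ge1}\Big(8|S|\zeta\sum_{\ell\ge1}\ell^{1+\log\zeta}\Big)^n,$$
which tends to $0$ as $\zeta\to0$. ∎

Fix $\lambda\ge2$. Declare each link *open* independently with probability $1-e^{-\lambda j_X}$, and let $\omega$ be the set of open links. Define
$$B(\eta,\sigma)=\sum\{j_X:\ X\text{ is cut by }\eta,\ \sigma|_X\ne\eta|_X\}.$$

**Proposition 5.** Fix $q\in Q$, $x\in\mathbb Z^d$ and $Y\subset\mathbb Z^d$. To each $\omega$, and each $\sigma\in\Omega^q$ with $\sigma_x\ne q$ and $\sigma|_Y\equiv q$, one can assign a *skeleton* $\eta\in\Omega^q$ such that:

- **(S1)** $\eta=\sigma$ at $x$, on $Y$, on $\{y:\eta_y\notin Q\}$, and on every open link cut by $\eta$.
- **(S2)** $\eta_z-\eta_y\in\{0,\sigma_z-\sigma_y\}$ for neighbours $y,z$.

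Moreover, there are weights $w(\eta)\ge0$ on the possible skeletons, independent of $\sigma$, and a constant $C_1=C_1(d,|S|,K,a)$ such that
$$\mathbb P(\sigma\text{ has skeleton }\eta)\le w(\eta)e^{-\lambda B(\eta,\sigma)},\qquad\sum_\eta w(\eta)\,(C_1\lambda^5)^{-\|\eta\|}\le1. \tag{1}$$

*Proof.* **The exploration.** Enumerate the sites. Fix a well-ordering $\prec$ of the links in which all pairs come first. Start with $X_0=\{x\}$. Given $M_i=X_0\cup\dots\cup X_i$, set
$$\eta^i=q+\sum_{\gamma\in\Gamma(\sigma):\,\bar\gamma\cap M_i\ne\emptyset}u_\gamma,\qquad U_i=\bigcup_{\gamma\in\Gamma(\sigma):\,\bar\gamma\cap M_i=\emptyset}\bar\gamma .$$
The sets $U_i$ decrease, $U_i\cap M_i=\emptyset$, and $\eta^l=\sigma$ off $U_i$ for all $l\ge i$. Step $i+1$ is as follows.

- **(a)** Suppose some $y\notin M_i$ has $\eta^i_y\notin Q$, or has $y\in Y$ and $\eta^i_y\ne q$. Then $X_{i+1}=\{y\}$ for the first such $y$.
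- **(b)** Otherwise, $X_{i+1}$ is the first open link that is cut by $\eta^i$ and meets $U_i$. If there is none, stop.

Steps of type (a) use distinct sites of the finitely many hulls, and each step of type (b) adds a contour. So the process stops, say at $\eta=\eta^k$. The stopping rule gives (S1), and (C2) gives (S2).

A step that adds no contour is of type (a), at a site $y\notin U_i$. There $\eta^i_y=\eta_y=\sigma_y$, which forces $\eta_y\notin Q$. By (C2),
$$k+1\le5\|\eta\|. \tag{2}$$

**Records.** The *record* of the run is $T=(X_0,\Gamma_0,\dots,X_k,\Gamma_k)$, where $\Gamma_i$ is the set of contours added at step $i$. It determines every $\eta^i$. We consider only records produced by some $(\sigma,\omega)$.

Let $O$ be the set of links chosen at steps of type (b). Let $F$ be the set of links $X\notin O$ such that, for some step $i$ of type (b), $X\prec X_i$ and $\eta^{i-1}$ cuts $X$. Let $F_2$ be the set of pairs in $F$ that are not cut by $\eta$. In any run with record $T$:

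$(*)$ If step $i$ has type (b), then every link $X\prec X_i$ that is cut by $\eta^{i-1}$ and meets $U_{i-1}$ is closed.

A link cut by $\eta^{i-1}$ but not by $\eta$ must meet $U_{i-1}$. So all pairs in $F_2$ are closed.

Suppose $X\in F$ is not cut by $\eta$, and let $i$ be a step witnessing $X\in F$. Then $X$ contains a pair $E$ cut by $\eta^{i-1}$, and $E\preceq X\prec X_i$. By $(*)$ this pair is closed, so $E\notin O$, and hence $E\in F_2$. Treating separately the links cut by $\eta$, (W2) gives
$$\sum_{X\in F}J_X\le2\|\eta\|+2\sum_{E\in F_2}J_E. \tag{3}$$

For $\sigma$ to produce $T$, the links in $O$ must be open. The pairs in $F_2$ and the links counted in $B(\eta,\sigma)$ must be closed, and these two families are disjoint. By (3) and $\lambda\ge2$,
$$\mathbb P(\sigma\text{ produces }T)\le e^{-\lambda B(\eta,\sigma)}e^{2\|\eta\|}\prod_{X\in O}\lambda j_X\prod_{X\in F}e^{-J_X}.$$

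Let $\omega'$ contain each link independently with probability $J_X/(1+J_X)$. Define the event $\mathcal A_T=\{O\subseteq\omega',\ F\cap\omega'=\emptyset\}$. Since $J_X\le K$,
$$\mathbb P(\mathcal A_T)\ge\prod_{X\in O}\frac{J_X}{1+K}\prod_{X\in F}e^{-J_X}.$$
Put $L=2\lambda(1+K)e^{2a}$. It follows that $\mathbb P(\sigma\text{ produces }T)\le w(T)e^{-\lambda B(\eta,\sigma)}$, where
$$w(T)=e^{2\|\eta\|}L^{k+1}\,\mathbb P(\mathcal A_T)\prod_{i=0}^k\tfrac12e^{-a|X_i|}.$$
Here each singleton $X_i$ contributes a factor $Le^{-a}/2\ge1$.

**Summing over records.** Fix $\omega'$. We claim that, among records with $\omega'\in\mathcal A_T$, each $X_i$ is determined by the preceding entries.

The type of step $i$ is so determined, and so is $X_i$ if the type is (a). If the type is (b), then $X_i$ is the first link of $\omega'$ that is cut by $\eta^{i-1}$ and was not chosen before. Indeed, an earlier such link would lie outside $F$, so it would equal some $X_l\in O$ with $l>i$. In a run producing $T$, that link is open and meets $U_{l-1}\subseteq U_{i-1}$. This contradicts $(*)$ and proves the claim.

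Given $X_i$, the set $\Gamma_i$ consists of contours whose hulls meet $X_i$. By (C3), the sum of $\prod_{\gamma\in\Gamma_i}\zeta^{|\gamma|}$ over all such sets is at most $e^{a|X_i|}$. Therefore
$$\sum_T\mathbf 1_{\mathcal A_T}(\omega')\prod_{i=0}^k\Big(\tfrac12e^{-a|X_i|}\prod_{\gamma\in\Gamma_i}\zeta^{|\gamma|}\Big)\le\sum_{k\ge0}2^{-k-1}=1.$$
Take expectations and apply (2) and (C2). Let $w(\eta)$ be the sum of $w(T)$ over records ending at $\eta$. This gives (1) with $C_1\lambda^5=e^2L^5\zeta^{-4}$. ∎

## 4. Partition functions

Fix $\Phi\in\mathcal C(J,a,\rho)$ and $h\in\mathbb H$. For $\sigma\in\Omega_V^q$ let
$$H_V(\sigma)=\sum_X\Phi_X(\sigma)-\sum_{x\in V}h(\sigma_x),\qquad Z_V^q=\sum_{\sigma\in\Omega_V^q}e^{-\beta H_V(\sigma)}.$$
Thus $\mu_V^q=e^{-\beta H_V}/Z_V^q$.

A link *crosses* $V$ if it meets both $V$ and $V^c$. Put $\operatorname{Per}(V)=\sum_{E\text{ crosses }V}J_E$. By (W1), $\operatorname{Per}(\Lambda_n)=o(|\Lambda_n|)$.

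Let $c_a=\max_{n\ge2}ne^{-a(n-2)}$ and $\delta=\min\{1/8,\rho/(24c_a)\}$. By (W2),
$$3\delta\sum_{X\text{ crosses }V}|X|j_X\le\tfrac\rho4\operatorname{Per}(V). \tag{4}$$
Take $\lambda=2(r+2)\beta$. Throughout Sections 4 and 5, $\beta\ge1$ is so large that
$$C_1\lambda^5\le e^{\beta\rho/4}\qquad\text{and}\qquad e^{-\beta\rho/4}\le\delta, \tag{5}$$
where $C_1$ is valid for both spin spaces $S$ and $S^2$.

Write $\operatorname{Ent}$ for Shannon entropy. For a translation-invariant probability measure $\nu$, let $\mathsf s(\nu)$ be its entropy density, and let
$$\mathsf e(\nu)=\sum_{X\ni0}\frac{\nu(\Phi_X)}{|X|}-\nu(h(\sigma_0)),\qquad\mathcal F(\nu)=\mathsf s(\nu)-\beta\mathsf e(\nu).$$
We use the variational principle [G, Ch. 15]. It says that $\mathcal F$ is upper semicontinuous, that
$$p:=\max\mathcal F=\lim_n|\Lambda_n|^{-1}\log Z^q_{\Lambda_n},$$
and that the maximizers are exactly the translation-invariant Gibbs measures. Define
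$$p_q=\max\{\mathcal F(\nu):\nu(\sigma_0\ne q)\le\delta\},\qquad p^*=\max_{q\in Q}p_q .$$
Constant configurations give $p_q\ge\beta h(q)$, so $p^*\ge0$. Call $q$ *stable* if $p_q=p$.

Finally, set
$$\chi_\eta(\sigma)=\mathbf 1\{\sigma=\eta\text{ on }\{\eta\notin Q\}\}\,e^{-(r+2)\beta B(\eta,\sigma)}.$$
Call $(V,q)$ *good* if $\mu_V^q(\chi_\eta)\le e^{-\beta\rho\|\eta\|/2}$ for all $\eta\in\Omega_V^q$.

Every skeleton is non-constant, so it has $\|\eta\|\ge1$. Hence Proposition 5 with $Y=V^c$, together with (5), shows that for good $(V,q)$ and every $x$,
$$\mu_V^q(\sigma_x\ne q)\le\sum_\eta w(\eta)\mu_V^q(\chi_\eta)\le e^{-\beta\rho/4}\le\delta. \tag{6}$$

**Lemma 6.** Let $\eta\in\Omega_V^q$, and put $V_b=\{y\in V:\eta_y=b\}$ for $b\in Q$. Then
$$\mu_V^q(\chi_\eta)\le e^{-\beta\rho\|\eta\|}\,\frac{\prod_{b\in Q}Z^b_{V_b}}{Z_V^q}.$$

*Proof.* Let $\sigma\in\Omega_V^q$ agree with $\eta$ on $\{\eta\notin Q\}$. Let $\sigma^b\in\Omega^b_{V_b}$ equal $\sigma$ on $\{\eta=b\}$ and $b$ elsewhere. The identity
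$$\Phi_X(\sigma)=\Phi_X(\eta)+\sum_b\Phi_X(\sigma^b)$$
holds if $\sigma|_X=\eta|_X$, since then $\sigma^b\equiv b$ on $X$ for every $b$. It also holds if $\eta|_X$ is constant with value in $Q$.

The only remaining sets are the links counted in $B(\eta,\sigma)$, and for each of them the error is at most $(r+2)j_X$. The field terms split exactly. So by (P),
$$H_V(\sigma)\ge\sum_bH_{V_b}(\sigma^b)+\rho\|\eta\|-(r+2)B(\eta,\sigma).$$
The map $\sigma\mapsto(\sigma^b)_b$ is injective, so summing over $\sigma$ proves the lemma. ∎

The next lemma replaces the cluster expansion. It holds for sets $V$ of any shape.

**Lemma 7.** If $\mu_V^q(\sigma_x\ne q)\le\delta$ for all $x$, then $\log Z_V^q\le p_q|V|+\frac{\beta\rho}4\operatorname{Per}(V)$.

*Proof.* Write $\mu=\mu_V^q$ and $n=|V|\ge1$. We stack independent samples of $\mu$ on all translates of $V$, in random order, and look from above.

Precisely, for $v\in\mathbb Z^d$ take independent samples $\tau^v\sim\mu$ and independent uniform variables $t_v\in[0,1]$. Let $\ell(y)$ be the $v\in y-V$ with the smallest $t_v$, and set $\sigma_y=\tau^{\ell(y)}_{y-\ell(y)}$.

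The law $\nu$ of $\sigma$ is translation invariant, and $y-\ell(y)$ is uniform on $V$. Even conditionally on $(t_v)$, we have $\sigma_y\ne q$ with probability at most $\delta$. So $\mathcal F(\nu)\le p_q$.

*Entropy.* The visible set $D_v=\{u\in V:\ell(u+v)=v\}$ contains each $u\in V$ with probability $1/n$. Order $V$. For fixed $D\subseteq V$ and $\tau\sim\mu$, the chain rule gives
$$\operatorname{Ent}(\tau|_D)\ge\sum_{u\in D}\operatorname{Ent}(\tau_u\mid\tau_{u'},\,u'<u).$$
So, given $(t_v)$, the visible part of each sample has entropy at least $\operatorname{Ent}(\mu)/n$ on average. The samples are independent, and conditioning reduces entropy. Summing over the translates of $V$ inside a large box gives $n\,\mathsf s(\nu)\ge\operatorname{Ent}(\mu)$.

*Energy.* The one-body terms in $n\,\mathsf e(\nu)$ and $\mu(H_V)$ agree exactly. Fix a link $X$. Let $m$ count the $v$ with $X-v\subseteq V$, and let $N$ count the $v$ with $(X-v)\cap V\ne\emptyset$. Then $m\le n\le N$.

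Each of the $m$ indices has probability $1/N$ of carrying the smallest $t_v$ among the $N$. In that case all of $\sigma|_X$ is read from $\tau^v$. The remaining event has probability $(N-m)/N$.

Both $|\mu(\Phi_{X-v})|$ and the conditional expectation of $|\Phi_X(\sigma)|$ given $(t_v)$ are at most $\delta|X|j_X$. Therefore
$$\Big|n\,\nu(\Phi_X)-\sum_v\mu(\Phi_{X-v})\Big|\le\delta|X|j_X\Big[\Big(1-\frac nN\Big)m+\frac nN(N-m)+(N-m)\Big].$$
The bracket is at most $3(N-m)$, and $N-m$ is the number of translates of $X$ that cross $V$. Sum over translation classes of links and use (4). This gives $n\,\mathsf e(\nu)\le\mu(H_V)+\frac\rho4\operatorname{Per}(V)$.

Since $\log Z_V^q=\operatorname{Ent}(\mu)-\beta\mu(H_V)$, the lemma follows. ∎

We now obtain the counterpart of the main estimate of [Z].

**Proposition 8.** We have $p^*=p$, so some $q$ is stable. For all $q\in Q$ and all finite $V$,
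$$\log Z_V^q\le p|V|+\tfrac{\beta\rho}4\operatorname{Per}(V). \tag{7}$$

*Proof.* We prove (7) with $p^*$ in place of $p$. Taking $V=\Lambda_n$ then gives $p\le p^*$, and $p^*\le p$ is trivial.

Suppose the bound fails. Choose a violating $V$ of least cardinality, and then choose $q$ maximizing $Z_V^q$. We show that $(V,q)$ is good. Let $\eta\in\Omega_V^q$.

If $V_b=V$ for some $b$, then the ratio in Lemma 6 is at most $1$. Otherwise every $V_b$ is smaller than $V$ and satisfies the bound. A pair crossing $V_b$ is cut by $\eta$, unless $b=q$ and the pair crosses $V$. Hence
$$\sum_b\operatorname{Per}(V_b)\le\operatorname{Per}(V)+2\|\eta\|.$$
Also $p^*\sum_b|V_b|\le p^*|V|$, and $(V,q)$ violates the bound. So the ratio is at most $e^{\beta\rho\|\eta\|/2}$.

Thus $(V,q)$ is good. By (6) and Lemma 7 it satisfies the bound, a contradiction. ∎

**Proposition 9.** If $q$ is stable, then $(V,q)$ is good for every finite $V$.

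*Proof.* Choose $\nu$ with $\mathcal F(\nu)=p$ and $\nu(\sigma_0\ne q)\le\delta$. We first show that, for $A\subseteq V$,
$$\log Z_V^q\ge\log Z^q_{V\setminus A}+p|A|-\tfrac{\beta\rho}4\operatorname{Per}(A). \tag{8}$$
Use the inequality $\log Z_V^q\ge\operatorname{Ent}(\pi)-\beta\pi(H_V)$. Take $\pi$ to be the product of $\mu^q_{V\setminus A}$ on $V\setminus A$ and the marginal $\nu_A$ on $A$. Conditioning each spin on its lexicographic past gives $\operatorname{Ent}(\nu_A)\ge|A|\,\mathsf s(\nu)$.

Let $\sigma'$ be $\sigma$ reset to $q$ on $A$. Then
$$\pi(H_V)-\mu^q_{V\setminus A}(H_{V\setminus A})-|A|\,\mathsf e(\nu)=\sum_{X\text{ crosses }A}\Big[\pi\big(\Phi_X(\sigma)-\Phi_X(\sigma')\big)-\frac{|X\cap A|}{|X|}\nu(\Phi_X)\Big].$$
The difference $\Phi_X(\sigma)-\Phi_X(\sigma')$ vanishes when $\sigma\equiv q$ on $X\cap A$. So each summand is at most $3\delta|X|j_X$, and (4) gives (8).

Now let $\eta\in\Omega_V^q$ and $A=\{\eta\ne q\}$, so that $V_q=V\setminus A$. We have
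$$\operatorname{Per}(A)+\sum_{b\ne q}\operatorname{Per}(V_b)\le2\|\eta\|,\qquad\sum_{b\ne q}|V_b|\le|A|.$$
By (7), (8) and $p\ge0$, the ratio in Lemma 6 is at most $e^{\beta\rho\|\eta\|/2}$. ∎

## 5. The pure phases

**Proposition 10.** For every local function $f$ there is a sequence $\varepsilon_f(n)\to0$, independent of $\Phi\in\mathcal C(J,a,\rho)$ and $h$, with the following property. Let $q$ be stable, and let $\Lambda,\Lambda'\supseteq\Lambda_n$ be boxes. Then
$$|\mu^q_\Lambda(f)-\mu^q_{\Lambda'}(f)|\le\varepsilon_f(n),\qquad|\operatorname{Cov}_{\mu^q_\Lambda}(f,g)|\le\varepsilon_f(n)\|g\|_\infty$$
for every local $g$ that depends only on spins outside $\Lambda_n$.

*Proof.* **Swapping.** Sample $\boldsymbol\sigma=(\sigma,\sigma')$ from $\mu^q_\Lambda\otimes\mu^q_{\Lambda'}$. For links meeting $\Lambda\cup\Lambda'$, put
$$W_X=\beta\big(2j_X-\Phi_X(\sigma)-\Phi_X(\sigma')\big)\in[0,\lambda j_X].$$
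Given $\boldsymbol\sigma$, declare these links *active* independently with probabilities $1-e^{-W_X}$. Almost surely, finitely many are active. We may couple so that all active links belong to a copy of $\omega$ that is independent of $\boldsymbol\sigma$.

The joint probability of $\boldsymbol\sigma$ and the active set is proportional to $\prod_{X\text{ active}}(e^{W_X}-1)$ times the one-body Boltzmann factors.

Let $\Delta=\{y:\sigma_y\ne\sigma'_y\}$. Join two sites of $\Delta$ if an active link contains both. Let $\mathcal K$ be the union of the resulting clusters that meet the support $A$ of $f$.

On the event $\{\mathcal K\subseteq\Lambda_n\}$, exchange $\sigma$ and $\sigma'$ on $\mathcal K$. This preserves $\Delta$, $\mathcal K$ and the one-body factors. It also preserves $W_X$ for active $X$, because $X\cap\Delta$ is either inside $\mathcal K$ or disjoint from it.

The exchange is therefore a measure-preserving involution of this event. It reverses the sign of $f(\sigma)-f(\sigma')$ and fixes $g(\sigma)$. Hence
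$$\big|\mathbb E[(f(\sigma)-f(\sigma'))g(\sigma)]\big|\le2\|f\|_\infty\|g\|_\infty\,\mathbb P(\mathcal K\not\subseteq\Lambda_n).$$
The choices $g=1$ and $\Lambda=\Lambda'$ give the two quantities in the statement. It remains to bound the probability.

**Clusters are small.** For $x\in A\cap\Delta$, apply Proposition 5 to $\boldsymbol\sigma$. Use the product group $S^2$, the ground states $Q^2$, the boundary value $(q,q)$ and $Y=\emptyset$. Call the skeleton $\boldsymbol\eta=(\eta,\eta')$ and the weights $w_x$.

The cluster of $x$ lies in $\{\boldsymbol\eta\ne(q,q)\}$. Indeed, an open link joining this set to a site $z$ outside it is cut by $\boldsymbol\eta$. Then (S1) gives $\boldsymbol\sigma_z=(q,q)$, so $z\notin\Delta$.

Every site outside $\Lambda$ is joined to infinity by a path outside $\Lambda$, along which $\sigma\equiv q$. So (S2) gives $\eta\in\Omega^q_\Lambda$, and likewise $\eta'\in\Omega^q_{\Lambda'}$. Furthermore,
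$$2B(\boldsymbol\eta,\boldsymbol\sigma)\ge B(\eta,\sigma)+B(\eta',\sigma'),\qquad\|\boldsymbol\eta\|\le\|\eta\|+\|\eta'\|.$$
By (1), (S1) and Proposition 9, the skeleton equals $\boldsymbol\eta$ with probability at most
$$w_x(\boldsymbol\eta)\,\mu^q_\Lambda(\chi_\eta)\,\mu^q_{\Lambda'}(\chi_{\eta'})\le w_x(\boldsymbol\eta)e^{-\beta\rho\|\boldsymbol\eta\|/2}.$$

The right side is summable by (1) and (5), and it does not depend on $\Lambda,\Lambda',\Phi,h$. Sum it over $x\in A$ and over the $\boldsymbol\eta$ that differ from $(q,q)$ somewhere outside $\Lambda_n$. The result bounds $\mathbb P(\mathcal K\not\subseteq\Lambda_n)$ and tends to $0$. ∎

For stable $q$, the limit $\mu^q$ therefore exists along all sequences of boxes exhausting $\mathbb Z^d$. It is a translation-invariant Gibbs measure, and it satisfies (6). The covariance bound passes to the limit and shows that $\mu^q$ has a trivial tail. Hence $\mu^q$ is extremal [G, Ch. 7].

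We also obtain a continuity property.

**(Cont)** *Suppose $(\Phi^k,h^k)\to(\Phi,h)$ term by term within $\mathcal C(J,a,\rho)\times\mathbb H$, and $q$ is stable for every $k$. Then $q$ is stable in the limit, and the measures $\mu^q$ converge to the measure $\mu^q$ of the limit.*

Indeed, $\sum_{X\ni0}\|\Phi^k_X-\Phi_X\|_\infty\to0$ by dominated convergence. So $p$, $p_q$ and each $\mu^q_{\Lambda_n}(f)$ converge, and Proposition 10 is uniform in $k$.

## 6. Proof of the main results

We first show that the hypotheses survive small perturbations. For $\eta\in\Omega^q$ and $v\in\mathbb Z^d$,
$$\#\{y:\eta_y\ne\eta_{y+v}\}\le|v|\cdot\#\{\text{neighbour pairs cut by }\eta\}. \tag{9}$$
To see this, fix a path of $|v|$ steps from $0$ to $v$. If $\eta_y\ne\eta_{y+v}$, then some step of its translate by $y$ is cut. The index of that step and the cut pair determine $y$. This is a form of the crossing estimate of [JKM, §3].

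**Lemma 11.** Let $J$ be a $K$-weight, $\Phi\in\mathcal C(J,a,\rho)$ and $\epsilon=\min(\rho,1)/8$. Let $\psi_X\ge0$ be translation invariant, with $\psi_{\{0\}}\le\epsilon$. For $v\ne0$ put
$$I(v)=\sum_{X\ni0,v}e^{a(|X|-2)}\psi_X,$$
and assume $\sum_v|v|I(v)\le\epsilon$. Then there is a $2K$-weight $J'$ such that $\Phi+\Psi\in\mathcal C(J',a,\rho/2)$ for every normalized $\Psi$ with $\|\Psi_X\|_\infty\le\psi_X$.

*Proof.* Put $J'_{\{y,z\}}=J_{\{y,z\}}+I(y-z)$, and $J'_X=J_X+e^{a(|X|-2)}\psi_X$ for $|X|\ge3$. This is a $2K$-weight, and it dominates $\Phi+\Psi$ as required.

By (9) and (W3), the sum of $I(y-z)$ over the pairs cut by $\eta$ is at most $\epsilon\|\eta\|$. So the new value of $\|\eta\|$ is at most $(1+\epsilon)\|\eta\|$, and $|\sum_X\Psi_X(\eta)|\le2\epsilon\|\eta\|$. Finally, $(\rho-2\epsilon)/(1+\epsilon)\ge\rho/2$. ∎

### Proof of Theorem 1

Apply Sections 4 and 5 with $(2K,\rho/2)$ in place of $(K,\rho)$. This fixes $\delta$ and $\beta_0$. Let $\mathrm{St}(\Phi,h)$ be the set of stable $q$. Its definition does not involve the weight.

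**Part 1.** Only the bound on $h(q)$ remains. Apply (P) to configurations reset to $q$ outside a large box. This shows that $\Phi$ has nonnegative energy density under every translation-invariant measure. Since $\mu^q(\sigma_0=q)\ge\frac12$,
$$\beta\max h\le p=\mathcal F(\mu^q)\le\mathsf s(\mu^q)+\tfrac\beta2\big(h(q)+\max h\big).$$
The entropy density is at most the entropy of one spin, which is $O(\beta e^{-\beta\rho/8})$. The bound follows.

**Part 2.** Let $\nu$ be a translation-invariant Gibbs measure, and let $A$ be a box. For $t\in\mathbb R^{S^A}$, add $-\sum_vt(\sigma|_{A+v})$ to the Hamiltonian. By Lemma 11, for $t$ near $0$ the normalized interactions all lie in one class $\mathcal C(J',a,\rho/2)$.

The function
$$P(t)=\max_{\nu'}\big[\mathcal F(\nu')/\beta+\nu'(t(\sigma|_A))\big]$$
is finite and convex. The marginal on $A$ of any translation-invariant Gibbs measure at $t$ is a subgradient of $P$ at $t$. So at each small $t$ where $P$ is differentiable, $\nabla P(t)$ is the marginal of a stable phase at $t$. By (Cont), every limit of such gradients as $t\to0$ is the marginal of some $\mu^q$ with $q\in\mathrm{St}(\Phi,h)$.

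The subdifferential of a finite convex function at a point is the closed convex hull of the limits of gradients there [Ro, Thm. 25.6]. Hence $\nu$ agrees on $A$ with a convex combination of the stable $\mu^q$. Let $A\uparrow\mathbb Z^d$ and take a convergent subsequence of the coefficients. This proves the claim for $\nu$.

If $\nu$ is only periodic, the average of its translates is such a combination. The $\mu^q$ are extremal, and the extremal decomposition of a Gibbs measure is unique [G, Ch. 7]. So $\nu$ is such a combination too.

**Part 3.** For $\emptyset\ne R\subseteq Q$, let $\mathbb H_R$ be the set of vectors in $\mathbb H$ supported on $R$. Let $\Pi_R$ restrict a vector to $R$ and subtract its mean over $R$. It maps into $\mathbb H_R$ and has norm at most $2$ for the sup norm.

If $\nu(\sigma_0\ne q)\le\delta$, then
$$|\nu(u(\sigma_0))-u(q)|\le2\delta\|u\|_\infty\qquad\text{for all }u\in\mathbb H. \tag{10}$$
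Put $\varphi=(p_q/\beta)_{q\in Q}$. By (10), the map $h\mapsto\varphi(h)-h$ is $2\delta$-Lipschitz.

So $\Theta=\Pi_Q\varphi$ differs from the identity of $\mathbb H$ by a map with Lipschitz constant at most $4\delta\le\frac12$. By the contraction principle, $\Theta$ is a bi-Lipschitz bijection. By Proposition 8, the stable phases are the maximizers of $p_q$, and hence of $\Theta(h)(q)$.

**Part 4.** Write the parameter $\xi=(t,h)$ as $(v,u)$. Here $u\in\mathbb H_R$, and $v$ consists of $t$ and the component of $h$ in a fixed complement of $\mathbb H_R$.

The map $\Pi_R\varphi(v,u)-u$ is $\frac12$-Lipschitz in $u$ and Lipschitz in $v$. So the equation $\Pi_R\varphi=0$ defines a Lipschitz graph $u=g(v)$. On this graph, the condition $\mathrm{St}=R$ consists of strict inequalities. It therefore holds over an open set of $v$. We show that $g$ is $C^1$ on that set.

For $q$ stable at $\xi$, let $m^q_\xi$ be the linear part of the affine map $\xi'\mapsto-\mathsf e_{\xi'}(\mu^q_\xi)$. By (Cont), it is continuous in $\xi$ on the set where $q$ is stable. If $q$ is stable at both $\xi$ and $\xi'$, the variational principle gives
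$$m^q_\xi(\xi'-\xi)\le\frac{p(\xi')-p(\xi)}\beta\le m^q_{\xi'}(\xi'-\xi).$$

The middle term does not depend on $q$. Put $\mathcal L_\xi=\Pi_R(m^q_\xi)_{q\in R}$. Then $\mathcal L_\xi(\xi'-\xi)=o(|\xi'-\xi|)$ as $\xi'\to\xi$ within $\{\mathrm{St}=R\}$.

By (10), the block $\mathcal L_\xi^u$ acting on $u$ is within $\frac12$ of the identity, so it is invertible. Since $g$ is Lipschitz, it follows that $g$ is differentiable, with the continuous derivative $-(\mathcal L^u_\xi)^{-1}\mathcal L^v_\xi$. ∎

### Proof of Corollary 2

Take $J_X=0$ for $|X|\ge3$.

If $d=1$, take $J_{\{0,v\}}=\kappa(v)+v^{-2}$. This is at most a constant times $\kappa(v)$, so (P) holds.

If $d\ge2$, take $J_{\{0,v\}}=\kappa(v)+\mathbf 1_{|v|=1}$. Arguing as for (9), the number of cut neighbour pairs is at most a constant times the number of cut coordinate edges. Each cut coordinate edge costs a fixed positive energy, so (P) holds. ∎

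### Proof of Corollary 3

Put $a=a_0/2$. Painting a large box with another ground state shows that all $q\in Q$ have the same energy per site. So normalizing $H^0$ produces no field, and it gives an interaction $\Phi^0$ with $\sum_X\Phi^0_X(\eta)=H^0(\eta)-H^0(q)$.

Take $J_X=e^{a(|X|-2)}\|\Phi^0_X\|_\infty$ for $|X|\ge3$. Take $J_E$ to be a large constant for neighbour pairs and for pairs within the range of $\Phi^0$, and zero otherwise. By (9), the classical Peierls condition implies (P).

Let $\psi_X$ be the norms of the terms of the normalized perturbation. Then $\psi_{\{0\}}=O(\varepsilon_0)$, and
$$\sum_v|v|I(v)\le2\sum_{X\ni0}|X|\,e^{a|X|}\operatorname{diam}(X)\|\Psi_X\|_\infty=O(\varepsilon_0).$$
So Lemma 11 applies when $\varepsilon_0$ is small. The constants in Theorem 1 do not depend on the particular weight, so $\beta_0$ is uniform in $\Psi$. ∎
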